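\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{plainstmt}[1]{\par\medskip\noindent\textbf{#1.}\ }{\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Mbar}{\overline M}
\newcommand{\Vss}{V^{\mathrm{ss}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}

\title{Convex Forms with Given Discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Integral forms with a given nonzero discriminant are known to fall into
finitely many classes if they are quadratic, binary, or ternary. We prove
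this for convex forms of any degree in any number of variables. The result
comes from a theorem on the Shafarevich conjecture for hypersurfaces: an
infinite sequence of hypersurfaces with good reduction outside $S$ must
accumulate, at some place in $S$, at a polystable form $F$ for which
$e^{-F}dx_1\cdots dx_n$ has a primitive with coefficients of the shape
(polynomial)$\,\cdot\,e^{-F}$. The same theorem proves the Shafarevich
conjecture for general linear systems of large dimension and for
Heisenberg-invariant hypersurfaces. The proof uses the Subspace Theorem and
the theorem of the fixed part.
\end{abstract}

\maketitle

Hermite showed that the integral quadratic forms in $n$ variables with a given
nonzero discriminant fall into finitely many classes under $\GL_n(\Z)$. Birch
and Merriman \cite{BM} proved the same for binary forms of any degree. Janbazi
and Shankar \cite{JS} proved it for ternary forms, using Faltings' finiteness
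theorem \cite{F1}.

For forms of degree $d\ge3$ in $n\ge4$ variables, the question is part of the
Shafarevich conjecture for hypersurfaces, formulated by Javanpeykar and
Loughran \cite{JL1}. This predicts that only finitely many smooth
hypersurfaces of given dimension and degree over a number field have good
reduction outside a given finite set $S$ of places. For $n\ge4$ it is known for
a short list of pairs $(n,d)$; see \cite{JL1} and \cite{JL2}. Lawrence and
Venkatesh \cite{LV} showed that such hypersurfaces over $\Q$ are not Zariski
dense if $n$ is large and $d$ is large in terms of $n$. Ellenberg, Lawrence, and
Venkatesh \cite{ELV} showed that they are sparse when counted by height.
Neither result gives finiteness.

This paper settles the question for convex forms. \emph{For all $n$ and $d$,
the convex integral forms with a given nonzero discriminant fall into finitely
many classes} (Corollary 3.3). This is not a matter of compactness: the
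interior of the cone of convex forms contains very singular forms, such as
$(x_1^2+\dots+x_n^2)^{d/2}$. When $d>n$ there is a similar statement for
indefinite forms (Theorem 3.2).

Both results follow from the main theorem, Theorem 2.5, which holds for all
$n$, $d$, and $S$ and over every number field. It says that infinitely many
hypersurfaces with good reduction outside $S$ must accumulate, at some place in
$S$, at a polystable form of a special kind, which we call \emph{exact}. This
falls short of the full Shafarevich conjecture, because exact polystable forms
do exist. For the same reason the case of arbitrary positive definite forms is
left open.

The diophantine part of the proof is the method of Corvaja and Zannier
\cite{CZ1}, \cite{CZ2}, applied on covers in which the boundary divisor breaks
into many components. Faltings \cite{F2} used such covers for certain
irreducible plane curves, and Zannier \cite{Z}, Levin \cite{L}, and Vojta
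\cite{V} combined them with the Subspace Theorem. Our covers come from level
structures on cohomology, as in \cite{JL3} and \cite{ELV}. The main new step is
Proposition 2.4, which shows that a boundary divisor does break up unless the
limit forms along it are exact. It applies to every subvariety of the moduli
space and allows arbitrary singularities in the limit. This is why we obtain
finiteness and not just degeneracy.

Section 1 defines exact forms and constructs the covers. Section 2 contains the
main theorem and its proof. Section 3 treats real forms, and Section 4 gives the
applications to linear systems.

\section{The Moduli Setting}

This section fixes notation and introduces the objects used in the proof.

Let $n\ge2$ and $d\ge3$. Let $V$ be the space of forms of degree $d$ in
$x_1,\dots,x_n$, and let $\Delta\in\Z[V]$ be the discriminant. The group $\GL_n$
acts on $V$ by substitution. Let $\Mbar=\operatorname{Proj}\Q[V]^{\SL_n}$, and
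write $F\mapsto[F]$ for the quotient map from the set $\Vss$ of semistable forms
to $\Mbar$. A nonzero form is \textbf{polystable} if its geometric
$\SL_n$-orbit is closed. We use the following facts from \cite{MFK}, over an
algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(i)] Nonsingular forms are polystable and have finite stabilizers. Their
classes make up the affine open subset $M=\{\Delta\ne0\}$ of $\Mbar$.
\item[(ii)] Each fiber of $\Vss\to\Mbar$ contains exactly one $\GL_n$-orbit of
polystable forms. This orbit lies in the closure of every orbit in the fiber.
\item[(iii)] For any variety $X$ over $\Mbar$, the projection
$X\times_{\Mbar}\Vss\to X$ takes closed $\GL_n$-invariant sets to closed sets.
\end{enumerate}

\begin{plainstmt}{Definition 1.1}
A form $F$ over a field $K$ of characteristic zero is \textbf{exact} if there
are polynomials $Q_1,\dots,Q_n\in K[x]$ such that
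\begin{equation}
\sum_{i=1}^n(\partial_iQ_i-Q_i\,\partial_iF)=1.\tag{1.1.1}
\end{equation}
\end{plainstmt}

Equation (1.1.1) says that $e^{-F}$ is the divergence of
$e^{-F}(Q_1,\dots,Q_n)$. Exactness is unaffected by field extensions and by
linear substitutions, hence also by scaling $F$. By linear algebra, $F$ fails
to be exact if and only if there is a linear functional $\ell\colon K[x]\to K$
with
\begin{equation}
\ell(1)\ne0\qquad\text{and}\qquad
\ell(\partial_iQ)=\ell(Q\,\partial_iF)\quad\text{for all $i$ and $Q$.}
\tag{1.1.2}
\end{equation}
A condition of this kind, phrased in terms of the Milnor fiber, occurs in
Walther's work on Bernstein--Sato polynomials \cite{W}.

Let $N=qd$ be a multiple of $d$ with $N\ge n$. For $F\in V$ put
\[
F^+=F+x_{n+1}^d+\dots+x_N^d .
\]
Let $T_F\subseteq\PP^{N-1}$ be the hypersurface $F^+=0$, and let $U_F$ be its
complement. Thus $T_F$ is an iterated cyclic cover, as in \cite{CT}, and it is
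smooth if and only if $\Delta(F)\ne0$. Put
\[
\Omega=\sum_{i=1}^N(-1)^{i-1}x_i\,
dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_N,
\qquad \omega_F=\Omega/(F^+)^q .
\]
Then $\omega_F$ is a regular differential form of top degree on $U_F$.

\begin{stmt}{Lemma 1.2}
A complex form $F$ is exact if and only if $\int_\gamma\omega_F=0$ for all
$\gamma\in H_{N-1}(U_F,\Q)$. The exact forms are a closed subset of $V(\C)$ in
the classical topology.
\end{stmt}

\begin{proof}
Write $G=F^+$. If $F$ is exact then so is $G$. The form $y^d$ in one variable
is not exact, since $Q'-d\,y^{d-1}Q$ has positive degree whenever $Q\ne0$. If
$F$ is not exact, a tensor product of functionals satisfying (1.1.2) therefore
shows that $G$ is not exact. So we may work with $G$.

The regular forms of top degree on $U_F$ are the forms $P\Omega/G^j$, where
$j\ge q$ and $P$ is homogeneous of degree $(j-q)d$. Those that are exterior
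derivatives of regular forms are spanned by
\begin{equation}
(G\,\partial_iQ-jQ\,\partial_iG)\,\Omega/G^{j+1},\qquad
j\ge q,\quad\deg Q=(j-q)d+1.\tag{1.2.1}
\end{equation}
Suppose that $\lambda$ is a linear functional on the regular top forms that
kills (1.2.1) but not $\omega_F$. Put
\begin{equation}
\ell(P)=(j-1)!\,\lambda(P\Omega/G^j)\qquad\text{if $\deg P=(j-q)d$,}\tag{1.2.2}
\end{equation}
and put $\ell(P)=0$ for homogeneous $P$ of all other degrees. Then $\ell$
satisfies (1.1.2) for $G$.

Conversely, let $\ell$ satisfy (1.1.2) for $G$. Taking $Q=x_iP$ and summing
over $i$ gives $\ell(GP)=j\,\ell(P)$ when $\deg P=(j-q)d$. Hence (1.2.2)
defines a functional $\lambda$, and it kills (1.2.1) but not $\omega_F$.

Thus $F$ is exact if and only if $\omega_F$ vanishes in the algebraic de Rham
cohomology of the smooth affine variety $U_F$. Grothendieck's comparison
theorem now gives the first assertion. The second follows, because a cycle in
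$U_F$ also lies in $U_{F'}$ for all $F'$ near $F$, and the period is continuous
in $F'$.
\end{proof}

From now until Section 4, fix $N\ge n+2$. Let $k$ be a number field, let
$\delta\in k^*$, and let $Y\subseteq V_k$ be the affine variety
$\Delta=\delta$. The groups $H^{N-2}(T_F,\Z)$ are torsion-free, and form a local
system $\Lambda$ on the space of nonsingular complex forms. For $m\ge1$ let
$Y_m\to Y$ be the finite \'etale cover that parametrizes bases of
$H^{N-2}_{\text{\'et}}(T_F,\Z/3^m\Z)$. The group $\SL_n$ acts on the family
$\{T_F\}$ through the first $n$ coordinates, so it acts on each $Y_m$.

\begin{stmt}{Lemma 1.3}
The action of $\SL_n$ on $Y_1$ has trivial stabilizers.
\end{stmt}

\begin{proof}
Let $g$ fix a complex point of $Y_1$ lying over $F$. Then $g$ has finite order
by (i), and acts trivially on $H^{N-2}(T_F,\Z)$ modulo $3$. By Minkowski's
lemma it acts trivially on $H^{N-2}(T_F,\C)$.

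The monomials $x_ix_{n+1}^{d-2}x_{n+2}$, $1\le i\le n$, are linearly
independent modulo the partial derivatives of $F^+$. By Griffiths \cite{G}, the
residues of the forms $x_ix_{n+1}^{d-2}x_{n+2}\,\Omega/(F^+)^{q+1}$ are then
linearly independent in $H^{N-2}(T_F,\C)$. Since $g$ acts on their span as it
acts on linear forms, $g=1$.
\end{proof}

By Luna's slice theorem, each $Y_m$ is therefore an $\SL_n$-torsor over its
affine quotient $M_m=Y_m/\SL_n$. The map $M_1\to M_k$ is finite, and the maps
$M_m\to M_1$ are finite and \'etale, with $Y_m=Y_1\times_{M_1}M_m$. Over $\C$
the local system $\Lambda$ descends to $M_1$, and $M_m$ parametrizes those
bases of $\Lambda/3^m\Lambda$ that lift the tautological basis of
$\Lambda/3\Lambda$.

\begin{plainstmt}{Definition 1.4}
Let $E$ be a smooth irreducible divisor on a smooth irreducible complex variety
$B$, and let $\Lambda$ be any local system of lattices on $B\setminus E$. Let
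$\Gamma$ be its monodromy group, and let $\Gamma_E\subseteq\Gamma$ be its
monodromy group on a punctured tubular neighborhood of $E$. We say that $E$ is
\textbf{split} if the $3$-adic closure of $\Gamma_E$ has infinite index in the
$3$-adic closure of $\Gamma$.
\end{plainstmt}

Consider the normalization of $B$ in the connected Galois cover given by the
monodromy modulo $3^m$. The number of prime divisors over $E$ in this
normalization is the index of $\Gamma_E$ in $\Gamma$ modulo $3^m$. It is
nondecreasing in $m$, and $E$ is split if and only if it is unbounded. In
particular, nothing changes if $B$ is replaced by an open subset that meets
$E$. So the definition extends to any prime divisor on a normal variety, with
$\Lambda$ given on a dense open subset.

\begin{stmt}{Lemma 1.5}
Let $f\colon B'\to B$ be a dominant morphism of normal varieties, and let $E'$
be a prime divisor on $B'$ that dominates $E$. If $E$ is not split for
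$\Lambda$, then $E'$ is not split for $f^*\Lambda$.
\end{stmt}

\begin{proof}
After shrinking, both pairs are smooth and $f^{-1}(E)=E'$. The fundamental
group of a punctured tubular neighborhood of $E$ is an extension of $\pi_1(E)$
by the cyclic group generated by a meridian, and likewise for $E'$. The map $f$
sends a meridian to a positive power of a meridian. Being dominant on $E'$, it
sends $\pi_1(E')$ onto a subgroup of finite index in $\pi_1(E)$. Hence
$\Gamma_{E'}$ has finite index in $\Gamma_E$. Since the monodromy group of
$f^*\Lambda$ is contained in $\Gamma$, the lemma follows.
\end{proof}

\section{The Main Theorem}

This section proves two propositions and then combines them. The first says
that integral points must approach a boundary divisor that is not split. The
second says that the limit forms along such a divisor are exact.

Here $k$ is a number field, $S$ is a finite set of places of $k$ containing the
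archimedean ones, and $\OO_S$ is the ring of $S$-integers. Absolute values are
normalized so that the product formula holds, and $H$ is the corresponding
multiplicative height on projective space. We use the Subspace Theorem of
Schmidt and Schlickewei in the following form \cite[\S7.2]{BG}.

\begin{stmt}{Theorem 2.1}
For each $v\in S$ let $L_{1,v},\dots,L_{l,v}$ be linearly independent linear
forms on $k^l$, and let $\epsilon>0$. Then the nonzero $y\in\OO_S^l$ with
\[
\prod_{v\in S}\prod_{j=1}^l|L_{j,v}(y)|_v\le H(y)^{-\epsilon}
\]
lie in finitely many proper linear subspaces of $k^l$.
\end{stmt}

It will be applied in the following situation.

\begin{stmt}{2.2}
Let $Z$ be a geometrically irreducible closed subvariety of dimension $r\ge1$ of
affine space over $k$, with coordinates $z_1,\dots,z_s$. Let $X$ be a smooth
projective variety with a birational morphism to the projective closure of $Z$.
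Let $D=\sum a_jD_j$ be the pull-back of the hyperplane at infinity. Assume that
the $D_j$ are geometrically irreducible and have simple normal crossings.

Let $P_1,P_2,\dots$ be $k$-points of $X\setminus D$ whose coordinates lie in
$\OO_S$. Assume that every proper closed subset of $X$ contains $P_i$ for only
finitely many $i$, and that for each $v\in S$ the $P_i$ converge to a point
$\xi_v\in X(k_v)$. Let $J$ be the set of all $j$ such that $D_j$ contains some
$\xi_v$.
\end{stmt}

\begin{stmt}{Proposition 2.3}
In the situation of \textup{(2.2)}, there is a constant $c$ with the following
property. Let $k'$ be a finite extension of $k$, and let
$\pi\colon X'\to X_{k'}$ be the normalization in a geometrically connected
Galois \'etale cover of $(X\setminus D)_{k'}$. Assume that each $P_i$ lifts to
a point $P_i'\in X'(k')$. Then, for some $j\in J$, the set $\pi^{-1}(D_j)$ has
at most $c$ geometric irreducible components.
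\end{stmt}

\begin{proof}
Choose an ample divisor $A$ on $X$ such that $A-D+bD_j$ is base point free for
all $j$ and all integers $0\le b\le3a_j$. The divisor $D$ is nef and big, so we
may put
\[
c=6r\,(A^{r-1}\cdot D)/(D^r).
\]
Let $\nu=\deg\pi$, and let $\nu_j$ be the number of geometric irreducible
components of $\pi^{-1}(D_j)$. After enlarging $k'$, all these components are
defined over $k'$. For $t>0$ let $L_t=H^0(X',t\pi^*D)$, regarded as a space of
rational functions. By asymptotic Riemann--Roch,
\begin{equation}
\dim L_t=\nu\,(D^r)\,\frac{t^r}{r!}+O(t^{r-1}).\tag{2.3.1}
\end{equation}

\begin{stmt}{Lemma 2.3.2}
The divisor $\pi^*D_j$ is a sum of $\nu_j$ disjoint effective Cartier divisors
with irreducible supports. If $C$ is one of them, then
$H^0(X',t\pi^*D-3ta_jC)$ has codimension at most
\[
\frac{3a_j\nu}{\nu_j}\,(A^{r-1}\cdot D_j)\,\frac{t^r}{(r-1)!}+O(t^{r-1})
\]
in $L_t$.
\end{stmt}

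\begin{proof}
Take a polydisc in $X(\C)$ in which $D$ is supported on coordinate hyperplanes.
Each connected component of its inverse image in $X'(\C)$ is dominated by a
cover obtained by extracting roots of the coordinates. Hence $\pi^{-1}(D_j)$ is
locally irreducible, and its irreducible components are disjoint. This gives
the first assertion. The Galois group permutes the components transitively, so
$\pi_*\OO_C$ has generic rank $\nu/\nu_j$ on $D_j$.

Let $0\le h<3ta_j$. Since $C$ agrees with $\pi^*D_j$ near its support, we have
\[
\OO_C(t\pi^*D-hC)\cong\OO_C\bigl(\pi^*(tD-hD_j)\bigr).
\]
The divisor $t(A-D)+hD_j$ is a sum of $t$ base point free divisors. A general
section of it vanishes at no associated point of $C$, so multiplication by that
section embeds the above sheaf in $\OO_C(t\pi^*A)$. Therefore
\[
h^0\bigl(\OO_C(t\pi^*D-hC)\bigr)\le h^0\bigl(D_j,\pi_*\OO_C\otimes\OO(tA)\bigr)
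=\frac{\nu}{\nu_j}(A^{r-1}\cdot D_j)\frac{t^{r-1}}{(r-1)!}+O(t^{r-2}).
\]
Summing over $h$ proves the lemma.
\end{proof}

Now suppose that $\nu_j>c$ for all $j\in J$. Let $S'$ be the set of places of
$k'$ over $S$. After passing to a subsequence, the $P_i'$ converge to a point
$\eta_w\in X'(k'_w)$ for each $w\in S'$. For each $j$ with $\pi(\eta_w)\in D_j$,
let $C_{j,w}$ be the summand of $\pi^*D_j$ that passes through $\eta_w$. Such
$j$ lie in $J$. Put
\[
L_{t,w}=H^0\Bigl(X',\,t\pi^*D-3t\sum_j a_jC_{j,w}\Bigr)\subseteq L_t .
\]
By (2.3.1), Lemma 2.3.2, and the choice of $c$, we can fix $t$ so large that
$\dim L_{t,w}\ge l/2$ for all $w\in S'$, where $l=\dim L_t$.

Put $\|P\|_w=\max\{1,|z_1(P)|_w,\dots,|z_s(P)|_w\}$, and let $u$ be a local
equation of $\pi^*D$ at $\eta_w$. Then $|u(P_i')|_w\asymp\|P_i\|_w^{-1}$ for
large $i$. Near $\eta_w$ we have $\sum a_jC_{j,w}=\pi^*D$. Thus $u^t\phi$ is
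regular at $\eta_w$ for $\phi\in L_t$, and $u^{-2t}\phi$ is regular there for
$\phi\in L_{t,w}$. Choose a basis $\phi_{1,w},\dots,\phi_{l,w}$ of $L_t$ that
contains a basis of $L_{t,w}$. For large $i$ we obtain
\begin{equation}
\prod_{w\in S'}\prod_{j=1}^l|\phi_{j,w}(P_i')|_w
\ll\prod_{w\in S'}\|P_i\|_w^{-tl/2}=H(P_i)^{-tl/2}.\tag{2.3.3}
\end{equation}
Here $H(P_i)$ is the height of $(1:z_1(P_i):\dots:z_s(P_i))$ over $k'$, and it
tends to infinity.

Fix a further basis $\phi_1,\dots,\phi_l$ of $L_t$. These functions are regular
on $X'\setminus\pi^{-1}(D)$, which is proper over $Z$, so they are integral
over $k'[Z]$. After multiplying them by constants, the vectors
$y_i=(\phi_1(P_i'),\dots,\phi_l(P_i'))$ lie in $\OO_{S'}^l$. They are nonzero
because $1\in L_t$, and $H(y_i)\ll H(P_i)^t$.

By (2.3.3), Theorem 2.1 applies to $y_i$ for all large $i$, with
$\epsilon=1/4$. Hence some nonzero element of $L_t$ vanishes at $P_i'$ for
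infinitely many $i$. This contradicts (2.2).
\end{proof}

We turn to the geometric half of the argument. In essence it shows that
$\omega_F$ cannot be orthogonal to all the vanishing cycles of a degeneration.
For isolated singularities with smooth total space, a local statement of this
kind follows from the freeness of the Brieskorn lattice; see Sun, Yu, and Zuo
\cite{SYZ}. We have no control over the singularities, so we use a global
residue instead.

\begin{stmt}{Proposition 2.4}
Let $B$ and $E$ be as in Definition 1.4. Let $b\mapsto F_b$ be a morphism
$B\to V$ such that $F_b$ is singular precisely when $b\in E$, and let $\Lambda$
be the local system with fibers $H^{N-2}(T_{F_b},\Z)$. If $E$ is not split,
then $F_e$ is exact for all $e\in E$.
\end{stmt}

\begin{proof}
Write $G_b$, $T_b$, $U_b$, and $\omega_b$ for $F_b^+$, $T_{F_b}$, $U_{F_b}$,
and $\omega_{F_b}$. For every $b\in B$, Poincar\'e duality and the exact
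sequence of the pair $(\PP^{N-1},T_b)$ give
\[
\HH_b:=H_{N-1}(U_b,\Q)\cong H_c^{N-1}(U_b,\Q)
\cong H^{N-2}(T_b,\Q)/H^{N-2}(\PP^{N-1},\Q).
\]
These groups are the stalks of a constructible sheaf $\HH$ on $B$. For
$b\notin E$ we identify $\HH_b$ with the primitive cohomology of $T_b$. It is a
Hodge structure, polarized up to sign by the cup product
$\langle\ ,\ \rangle$. For a regular top form $\eta$ on $U_b$ we normalize the
residue $\Res\eta\in\HH_b\otimes\C$ so that
\begin{equation}
\int_\gamma\eta=\langle\gamma,\Res\eta\rangle\qquad
\text{for all $\gamma\in\HH_b$.}\tag{2.4.1}
\end{equation}

Suppose that $F_e$ is not exact for some $e\in E$. By Lemma 1.2 this remains
true on a nonempty classical open subset of $E$. So, after moving $e$ and
shrinking $B$, we may assume that $\HH$ is locally constant on $E$.

A cycle in $U_e$ is also a cycle in $U_b$ for $b$ near $e$. This gives the
specialization map $\HH_e\to\HH_b$; let $W_b$ be its image. Since $\HH$ is
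locally constant on $E$, the images obtained in this way from the various
points of $E$ form a local subsystem $W\subseteq\HH$ on a punctured tubular
neighborhood of $E$. In other words, $W_b$ is stable under $\Gamma_E$.

Let $\mathbb D\subseteq B$ be a small disc that meets $E$ transversally at $e$,
and let $\mathbb D^*=\mathbb D\setminus\{e\}$. We need two lemmas.

\begin{stmt}{Lemma 2.4.2}
For $b\in\mathbb D^*$, the subspace $W_b$ is a Hodge substructure of $\HH_b$.
\end{stmt}

\begin{proof}
The $3$-adic closure of $\Gamma_E$ preserves $W_b\otimes\Q_3$. Since $E$ is not
split, a subgroup $\Gamma'$ of finite index in $\Gamma$ preserves $W_b$. Let
$w=\dim W_b$, and let $\sigma$ span $\bigwedge^wW_b$. As $\Gamma'$ preserves a
lattice, it acts on $\sigma$ by signs, and we may assume that it fixes
$\sigma$.

Pass to the finite \'etale cover of $B\setminus E$ defined by $\Gamma'$. By the
theorem of the fixed part (\cite[\S4.1]{D}, \cite[Theorem 7.22]{S}), the
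invariants $I=(\bigwedge^w\HH_b)^{\Gamma'}$ form a constant subvariation of
Hodge structure on this cover. Replace $\mathbb D$ by a finite cover branched
at $e$, so that $\mathbb D^*$ lifts and so that the family $\{T_b\}$ over
$\mathbb D$ is dominated by a semistable model. Let $\HH_{\lim}$ be the limit
mixed Hodge structure. Then $I\to\bigwedge^w\HH_{\lim}$ is an injective
morphism of mixed Hodge structures.

The specialization map $H^{N-2}(T_e,\Q)\to\HH_{\lim}$ factors through the
cohomology of the special fiber of the semistable model. It is therefore a
morphism of mixed Hodge structures \cite[Theorem 11.29]{PS}. So its image $W$
is a mixed Hodge substructure of $\HH_{\lim}$, and $\Q\sigma$ is one of
$\bigwedge^w\HH_{\lim}$. Hence $\Q\sigma$ is a Hodge substructure of $I$, and
therefore of $\bigwedge^w\HH_b$ for every $b\in\mathbb D^*$. Finally, the
Deligne torus preserves $W_b\otimes\R$ because it preserves its top exterior
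power.
\end{proof}

\begin{stmt}{Lemma 2.4.3}
There are homogeneous polynomials $R_b$ of degree $N(d-2)$ in $x_1,\dots,x_N$,
with coefficients regular in $b$, such that $R_e=0$ and such that the forms
$\eta_b=R_b\,\Omega/G_b^{N-q}$ satisfy
\[
\langle\Res\omega_b,\Res\eta_b\rangle=c_0\qquad\text{for all $b\notin E$,}
\]
where $c_0$ is a nonzero constant.
\end{stmt}

\begin{proof}
After a constant change of the first $n$ coordinates, all partial derivatives
of $G_e$ vanish at $p=(1,0,\dots,0)$. For $1\le i\le N$ write
\[
\partial_iG_b=\sum_{j=1}^Na_{ij}x_j,\qquad
a_{i1}=\partial_iG_b(p)\,x_1^{d-2},
\]
where the $a_{ij}$ are homogeneous of degree $d-2$, with coefficients regular
in $b$. Put $R_b=\det(a_{ij})$. The first column vanishes when $b=e$, so
$R_e=0$. Since $N(d-2)+N=(N-q)d$, the expression $\eta_b$ defines a form on
$U_b$.

The pole orders $q$ and $N-q$ add up to $N$. In this case the formula of
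Carlson and Griffiths \cite{CG} expresses the cup product as a Grothendieck
residue:
\[
\langle\Res\omega_b,\Res\eta_b\rangle
=c_0\Res_0\frac{R_b\,dx_1\wedge\dots\wedge dx_N}
{\partial_1G_b\cdots\partial_NG_b},
\]
where $c_0\ne0$ depends only on $N$ and $d$. By the transformation law
\cite[Ch.~5, \S1]{GH}, the residue on the right equals the residue of
$dx_1\wedge\dots\wedge dx_N/(x_1\cdots x_N)$, which is $1$.
\end{proof}

Now let $b\in\mathbb D^*$ be close to $e$. By Lemma 2.4.2 the cup product is
nondegenerate on $W_b$, and $\HH_b=W_b\oplus W_b^\perp$ as Hodge structures. By
Griffiths \cite{G}, the step of index $N-1-q$ in the Hodge filtration of
$\HH_b$ consists of the residues of forms with a pole of order at most $q$. It
is thus spanned by the single class $\Res\omega_b$. This class must therefore
lie in $W_b\otimes\C$ or in $W_b^\perp\otimes\C$.

Since $F_e$ is not exact, $\omega_e$ has a nonzero period on some cycle in
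$U_e$. By continuity so does $\omega_b$, and by (2.4.1) this rules out
$W_b^\perp\otimes\C$. Hence $\Res\omega_b\in W_b\otimes\C$.

Choose cycles $\gamma_1,\dots,\gamma_w$ in $U_e$ whose classes form a basis of
$W_b$. The matrix $(\langle\gamma_i,\gamma_j\rangle)$ is invertible and does
not depend on $b$. Expanding $\Res\omega_b$ in this basis and using (2.4.1)
gives constants $c_{ij}$ such that
\[
c_0=\langle\Res\omega_b,\Res\eta_b\rangle
=\sum_{i,j}c_{ij}\int_{\gamma_i}\omega_b\int_{\gamma_j}\eta_b .
\]
The $\gamma_i$ are compact and disjoint from $T_e$, and $R_e=0$. So the
right-hand side tends to zero as $b\to e$. This is a contradiction.
\end{proof}

Combining the two propositions gives the main theorem.

\begin{stmt}{Theorem 2.5}
Let $n\ge2$ and $d\ge3$. Let $F_1,F_2,\dots$ be forms of degree $d$ in $n$
variables over $\OO_S$, with $\Delta(F_i)\in\OO_S^*$, such that the points
$[F_i]\in M(k)$ are distinct. Then there are a place $v\in S$ and a form $F$
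over $\overline{k_v}$ such that:
\begin{enumerate}
\item[(a)] $F$ is polystable, singular, and exact; and
\item[(b)] a subsequence of the $[F_i]$ converges $v$-adically to $[F]$ in
$\Mbar$.
\end{enumerate}
\end{stmt}

\begin{proof}
We may pass to subsequences. We may also replace $k$ by a finite extension and
$S$ by the set of places over it. Since $\OO_S^*$ is finitely generated, we may
multiply the $F_i$ by units and assume that they all have the same discriminant
$\delta$. They are then $S$-integral points of the variety $Y$ of Section 1.

By the theorems of Chevalley--Weil and Hermite, for each $m$ there is a number
field over which all points of $Y_m$ above all the $F_i$ are rational. Enlarge
$k$ so that this field is $k$ when $m=1$. Lift each $F_i$ to $Y_1(k)$, and let
$P_i$ be the image of the lift in $M_1(k)$. The $P_i$ are distinct. For each
$m$, all points of $M_m$ above them are rational over one number field.

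The regular functions on $M_1$ are integral over $k[Y]$. After scaling a set of
generators, we therefore get an affine embedding of $M_1$ in which the $P_i$
have coordinates in $\OO_S$. Let $Z$ be minimal among the closed subsets of
$M_1$ that contain infinitely many $P_i$, and discard the other $P_i$. Then $Z$
is geometrically irreducible and has positive dimension.

By resolution of singularities we can choose $X$ and $D$ as in (2.2), such that
$Z\to M$ extends to a morphism $\mu\colon X\to\Mbar$. After enlarging $k$ and
passing to a subsequence, all the conditions of (2.2) hold. The map
$X\setminus D\to M$ is proper, so
\begin{equation}
\mu^{-1}(M)=X\setminus D.\tag{2.5.1}
\end{equation}

Apply Proposition 2.3 to a geometric component of
$(X\setminus D)\times_{M_1}M_m$, for each $m$. The number of components above
each $D_j$ is nondecreasing in $m$, and $J$ is finite. So there are an index
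$j$ and a place $v\in S$ such that $\xi_v\in D_j$ and such that the number of
components above $D_j$ is bounded. The $[F_i]$ converge $v$-adically to
$\mu(\xi_v)$. It remains to represent this point by a form as in (a).

This is an algebraic question, so we may identify $\overline{k_v}$ with $\C$ as
an abstract field. Then $\xi_v$ is a complex point of $D_j$, and $D_j$ is not
split for $\Lambda$.

Let $\widetilde Z\subseteq Y_1$ be the inverse image of $Z$; it is irreducible.
For $y\in\widetilde Z$ let $z(y)\in Z$ and $F_y\in Y$ be its images. The
rational map
\[
\Gm\times\widetilde Z\dashrightarrow X\times_{\Mbar}\Vss,\qquad
(a,y)\mapsto\bigl(z(y),\,a^dF_y\bigr)
\]
is generically finite onto its image. Let $B_0$ be the closure of the image. It
is $\GL_n$-invariant, so by (iii) it maps onto $X$. The inverse image of $D_j$
is thus a divisor on $B_0$ with a component $E_0$ that dominates $D_j$. Since
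$\GL_n$ is connected, $E_0$ is also invariant. By (iii) again, $E_0$ maps onto
$D_j$.

Let $B$ be the normalization of $B_0$ in the function field of
$\Gm\times\widetilde Z$, and let $E$ be a prime divisor on $B$ over $E_0$. The
second projection gives a family of forms $F_b$, $b\in B$. By (2.5.1), after
shrinking $B$ we are in the setting of Proposition 2.4. Scaling the first $n$
coordinates by $a$ identifies $T_{a^dF_y}$ with $T_{F_y}$. So the local system
of this family is the pull-back of the one on $X\setminus D$, and by Lemma 1.5
the divisor $E$ is not split.

By Proposition 2.4, the forms parametrized by a dense Zariski-open subset of
$E_0$ are exact. By Lemma 1.2, all forms parametrized by $E_0$ are exact. A
point of $E_0$ over $\xi_v$ now gives an exact semistable form $F'$ with
$[F']=\mu(\xi_v)$. By (ii), the closure of the orbit of $F'$ contains a
polystable form $F$ with $[F]=[F']$. It is exact by Lemma 1.2, and singular by
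(2.5.1).
\end{proof}

\section{The Convex Case}

For real forms, a functional as in (1.1.2) can often be obtained by integrating
over $\R^n$. The complex singularities of the form then play no role.

\begin{stmt}{Lemma 3.1}
Let $F$ be a real form whose gradient does not vanish on $\R^n\setminus\{0\}$.
Assume that $F$ is positive definite or that $d>n$. Then $F$ is polystable and
not exact.
\end{stmt}

\begin{proof}
Suppose that the orbit of $F$ is not closed. By Kempf \cite[\S4]{Ke}, $F$ has a
limit under a nontrivial one-parameter subgroup of $\SL_n$ defined over $\R$.
So there are real coordinates, with weights $r_1\le\dots\le r_n$ of sum zero
and $r_1<0$, in which every monomial of $F$ has nonnegative weight. The
monomial $x_1^d$ has negative weight, so $F$ is not definite. Since
$r_n\le-(n-1)r_1$, each monomial $x_1^{d-1}x_j$ has weight at most $(d-n)r_1$.
If $d>n$, then the gradient of $F$ vanishes at $(1,0,\dots,0)$. In either case
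we have a contradiction, so $F$ is polystable.

If $F$ is positive definite, then
\[
\ell(P)=\int_{\R^n}P\,e^{-F}\,dx
\]
satisfies (1.1.2), by integration by parts.

Now let $d>n$. For $0<\epsilon\le1$ put
\[
\ell_\epsilon(P)=\int_{\R^n}P\,e^{\sqrt{-1}F-\epsilon|x|^d}\,dx .
\]
We have $|\nabla F|\gg|x|^{d-1}$, and the derivatives of $e^{-\epsilon|x|^d}$
of order $a$ are $O(|x|^{-a})$, uniformly in $\epsilon$. Repeated integration
by parts away from the origin therefore shows that $\ell_\epsilon(P)$ has a
limit $\ell(P)$ as $\epsilon\to0$. This holds when $P$ is a polynomial, and
also when it is a polynomial times $|x|^{d-2}$. Hence
\[
\ell_\epsilon\bigl(\partial_iQ+\sqrt{-1}\,Q\,\partial_iF\bigr)
=\epsilon\,\ell_\epsilon\bigl(Q\,\partial_i|x|^d\bigr)\longrightarrow0
\]
for every polynomial $Q$. In polar coordinates,
\[
\ell_\epsilon(1)=\frac{\Gamma(n/d)}{d}
\int_{|x|=1}\bigl(\epsilon-\sqrt{-1}\,F(x)\bigr)^{-n/d}.
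\]
The argument of the integrand is at most $\pi n/2d<\pi/2$ in absolute value,
and its modulus is bounded away from zero. So $\ell(1)$ has positive real part.
Thus $\ell$ satisfies (1.1.2) for $-\sqrt{-1}\,F$, and $F$ is not exact.
\end{proof}

The following quantity measures how close a nonsingular real form is to having
a \emph{real} singular point:
\[
\kappa(F)=\inf_{g\in\GL_n(\R)}
\frac{\max_{|x|=1}|(F\circ g)(x)|}{\min_{|x|=1}|\nabla(F\circ g)(x)|}.
\]

\begin{stmt}{Theorem 3.2}
Let $n\ge2$ and $d\ge3$, let $\delta$ be a nonzero integer, and let $C>0$.
Consider the forms $F\in\Z[x_1,\dots,x_n]$ of degree $d$ with
$\Delta(F)=\delta$ and $\kappa(F)\le C$. Then:
\begin{enumerate}
\item[(a)] the positive definite ones lie in finitely many $\GL_n(\Z)$-orbits;
and
\item[(b)] if $d>n$, all of them lie in finitely many $\GL_n(\Z)$-orbits.
\end{enumerate}
\end{stmt}

\begin{proof}
Let $F_1,F_2,\dots$ be inequivalent forms that violate (a) or (b). The complex
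forms of discriminant $\delta$ over a given point of $M$ make up finitely many
closed $\SL_n(\C)$-orbits. By Borel and Harish-Chandra
\cite[Theorem 6.9]{BHC}, the integral points of each such orbit lie in finitely
many $\SL_n(\Z)$-orbits. So we may assume that the $[F_i]$ are distinct.

Choose $g_i\in\GL_n(\R)$ such that, on the unit sphere, $|F_i\circ g_i|$ has
maximum $1$ and $|\nabla(F_i\circ g_i)|\ge1/(2C)$. After passing to a
subsequence, the $F_i\circ g_i$ converge to a real form $F_\infty$ whose
gradient does not vanish on $\R^n\setminus\{0\}$. In case (a) we have
$F_\infty\ge0$. A real zero would then be a critical point, so $F_\infty$ is
positive definite. In both cases, $F_\infty$ is polystable and not exact by
Lemma 3.1.

Apply Theorem 2.5 with $k=\Q$, where $S$ consists of $\infty$ and the primes
dividing $\delta$. Let $v$ and $F$ be as in its conclusion. The coordinate ring
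of $M$ is generated by finitely many functions $I/\Delta^a$ with $I\in\Z[V]$.
For every prime $p$, their values at the $F_i$ are $p$-adically bounded. So the
$[F_i]$ stay in a compact subset of $M(\Q_p)$.

Since $F$ is singular, it follows that $v=\infty$, and then $[F]=[F_\infty]$.
By (ii), $F$ and $F_\infty$ lie in the same $\GL_n(\C)$-orbit. This is
impossible, because $F$ is exact and $F_\infty$ is not.
\end{proof}

\begin{stmt}{Corollary 3.3}
Let $n\ge2$ and $d\ge2$, and let $\delta$ be a nonzero integer. The forms
$F\in\Z[x_1,\dots,x_n]$ of degree $d$ and discriminant $\delta$ that are convex
as functions on $\R^n$ lie in finitely many $\GL_n(\Z)$-orbits.
\end{stmt}

\begin{proof}
The case $d=2$ is Hermite's. If $d\ge3$ is odd, then no nonzero form is convex.
So let $d\ge4$ be even. Then $F(x)=(F(x)+F(-x))/2\ge F(0)=0$. Since $F$ is
nonsingular, it is positive definite.

The set $\{F\le1\}$ is a symmetric convex body. By John's ellipsoid theorem,
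after a real linear substitution we have $n^{-d/2}\le F\le1$ on the unit
sphere. Euler's identity gives $|\nabla F|\ge d\cdot F$ there. Hence
$\kappa(F)\le n^{d/2}/d$, and Theorem 3.2a applies.
\end{proof}

In particular, the corollary covers all integral forms of even degree $d$ that
are sums of $d$-th powers of real linear forms.

\section{The Log Canonical Case}

Exactness can also be excluded by a bound on the singularities. Such a bound
applies at all places at once, so it gives cases of the Shafarevich conjecture
in which $k$ and $S$ are arbitrary.

\begin{stmt}{Theorem 4.1}
Let $d\ge n$, and let $L\subseteq V$ be a linear subspace defined over a number
field $k$. Assume that every nonzero member $F$ of $L$, over any algebraically
closed field containing $k$, is polystable, and that
$(\PP^{n-1},\frac nd\operatorname{div}F)$ is log canonical. Then, for every
$S$, the forms in $L$ with coefficients in $\OO_S$ and discriminant in
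$\OO_S^*$ give only finitely many points of $M$.
\end{stmt}

\begin{proof}
Suppose not. Since $\PP(L)(k_v)$ is compact, there is a sequence of such forms
$F_i$, with distinct $[F_i]$, that converges in $\PP(L)(k_v)$ for every
$v\in S$. By Theorem 2.5 and (ii), one of the limits is an exact form $F$. As
before, we may regard $F$ as a complex form.

Blowing up the origin shows that the log canonical threshold of $F$ at
$0\in\C^n$ is $n/d$. Take $N=d$ in Lemma 1.2, so that $q=1$. By the
Thom--Sebastiani formula \cite[Proposition 8.21]{Ko}, the threshold of $F^+$ at
the origin is $n/d+(d-n)/d=1$. Thus $(\PP^{d-1},T_F)$ is log canonical. This
means that $\omega_F=\Omega/F^+$ has at most logarithmic poles on a normal
crossings compactification of $U_F$. By Deligne \cite[Corollaire 3.2.13]{D},
its class in $H^{d-1}(U_F,\C)$ is nonzero. This contradicts Lemma 1.2.
\end{proof}

Each point of $M$ accounts for only finitely many hypersurfaces over $k$ with
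good reduction outside $S$ \cite[\S4]{JL1}. So Theorem 4.1 is the Shafarevich
conjecture for the integral members of $L$. Here are two examples.

First, suppose that all points of the hypersurface $F=0$ have multiplicity less
than $d/n$. Then its log canonical threshold exceeds $n/d$
\cite[Lemma 8.10]{Ko}. Also, in any coordinates $F$ has a monomial divisible by
$x_1^{d-a}$ for some $a<d/n$. With weights as in the proof of Lemma 3.1, this
monomial has weight at most $(d-an)r_1<0$, so $F$ is stable. The forms that do
have a point of multiplicity at least $d/n$ make up a closed cone of
codimension at least
\[
\binom{\lceil d/n\rceil+n-2}{n-1}-(n-1).
\]
Theorem 4.1 therefore applies to a general subspace $L$ of this dimension. For
fixed $n$ and $d\to\infty$, the dimension is asymptotic to $n^{1-n}\dim V$.

Second, let $n$ be an odd prime dividing $d$. Let $L$ be the space of forms
that are invariant under the Heisenberg group, which is generated by the cyclic
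shift of the variables and by $x_j\mapsto e^{2\pi\sqrt{-1}j/n}x_j$. The log
canonicity required in Theorem 4.1 is a theorem of Cheltsov and Shramov
\cite[Theorem 3.4]{CS}. The stabilizer of a form whose orbit is not closed lies
in a proper parabolic subgroup \cite[\S3]{Ke}, whereas the Heisenberg group
acts irreducibly. So all nonzero members of $L$ are polystable, and the theorem
applies.

Finally, the following example shows that exactness is a real obstacle for the
method. It uses polynomials studied by Freudenburg \cite{Fr}:
\[
A=xz-y^2,\qquad R=x^3+yA,\qquad C=zA^2+2x^2yA+x^5 .
\]
Let $F=AC$. This septic has just one singular point. It is a triple point with
a single tangent line, which meets the curve there with multiplicity $6$. By the
Hilbert--Mumford criterion, $F$ is stable.

Let $\theta$ be the vector field
$P\mapsto\det\partial(A,C,P)/\partial(x,y,z)$. It has divergence zero and kills
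$F$, and the identity $xC=R^2+A^3$ gives $\theta R=-F$. So $R\theta$ kills $F$
and has divergence $-F$. A functional as in (1.1.2) would therefore have
$\ell(F)=0$. But it would also have $\ell(F)=\frac37\ell(1)\ne0$, by Euler's
identity. Hence $F$ is exact, and Theorem 2.5 does not rule out sequences that
accumulate at $[F]$.

\end{document}
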